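\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\MST}{\mathsf{MST}}
\newcommand{\TSP}{\mathsf{TSP}}
\newcommand{\br}{\mathsf{br}}
\newcommand{\near}{\mathsf{near}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\E}{\mathbb E}

\title{Improved Algorithms and a Superlinear Lower Bound for Estimating TSP Cost in General Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many distance queries are needed to estimate the cost of a traveling salesman (TSP) tour in an $n$-point metric to within a factor below $2$. Chen, Khanna and Tan showed that $\tO(n^{1.5})$ queries suffice if a minimum spanning tree (MST) is given, or if some MST has only weight-$1$ edges. Azarmehr and Behnezhad recently handled all metrics with $O(n^{2-\eps})$ queries, for a small constant $\eps>0$.

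We show that $\tO(n^{1.5})$ queries suffice in every metric. Under either assumption of Chen, Khanna and Tan, we lower the exponent from $1.5$ to $1+\gamma$ for any $\gamma>0$, which is the best possible exponent. We then show that no such bound holds in general: every factor below $2$ requires $n^{1.25-o(1)}$ queries. The exact exponent for general metrics remains open.
\end{abstract}

\section{Introduction}

The cost of an optimal TSP tour in a metric lies between the MST cost and twice the MST cost. Czumaj and Sohler \cite{CS09} estimate the MST cost to within $1+\eps$ using $\tO(n)$ distance queries, so a $(2+\eps)$-approximation of the TSP cost needs only nearly linearly many queries. At the other end, a $(1+\eps_0)$-approximation needs $\Omega(n^2)$ queries for some $\eps_0>0$ \cite{CKK20}. This paper is about the cost of going just below the factor $2$.

For graphic metrics and $(1,2)$-metrics, $\tO(n)$ queries suffice for this task \cite{CKK20,Beh21,BRRS24}. Chen, Khanna and Tan \cite{CKT23a} gave $\tO(n^{1.5})$-query algorithms for two wider settings. In the first, distances are positive integers and the weight-$1$ edges contain a spanning tree. In the second, an MST is part of the input. Azarmehr and Behnezhad \cite{AB26} then gave the first subquadratic algorithm for all metrics. It makes $O(n^{2-\eps})$ queries for an unspecified constant $\eps>0$. (It reads all distances from a net of up to $n^{1-a/10}$ points, with $a<1$, so its bound is not below $n^{1.9}$.) We know of no earlier superlinear lower bound for factors close to $2$.

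\subsection{Our Results}

An \emph{$\alpha$-approximation} is a randomized algorithm whose output lies in $[\TSP,\alpha\cdot\TSP]$ with probability at least $2/3$. Our main result obtains the bound of \cite{CKT23a} with no assumption on the metric.

\begin{theorem}\label{thm:general}
For some universal constant $\delta>0$, there is a $(2-\delta)$-approximation for the TSP cost of an arbitrary $n$-point metric that performs $\tO(n^{1.5})$ queries.
\end{theorem}

In the two settings of \cite{CKT23a} we determine the exponent.

\begin{theorem}\label{thm:special}
For every $\gamma>0$ there are $\delta>0$ and a $(2-\delta)$-approximation that performs $O(n^{1+\gamma})$ queries, provided that an MST is given, or that distances are positive integers and some MST has only weight-$1$ edges. In both settings, every fixed factor below $2$ requires $\Omega(n)$ queries.
\end{theorem}

One would most like a nearly linear bound for all metrics, as holds for the MST cost. This is impossible.

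\begin{theorem}\label{thm:lower}
For all $\eps,\gamma>0$, every $(2-\eps)$-approximation for general metrics requires $\Omega(n^{1.25-\gamma})$ queries. This holds even if all distances lie in $\{n^{-2},1,2\}$.
\end{theorem}

So knowing an MST saves a polynomial factor in queries, and allowing near-duplicate points makes $(1,2)$-TSP polynomially harder. Table~\ref{tab} compares the bounds. As in \cite{CKT23a}, our constants $\delta$ are very small.

\begin{table}[h]\centering
\begin{tabular}{|l|c|c|c|}\hline
Setting & Previous upper bound & Upper bound here & Lower bound here\\\hline
General metrics & $O(n^{2-\eps})$ \cite{AB26} & $\tO(n^{1.5})$ & $n^{1.25-o(1)}$\\\hline
MST given & $\tO(n^{1.5})$ \cite{CKT23a} & $O(n^{1+\gamma})$ & $\Omega(n)$\\\hline
Weight-$1$ MST & $\tO(n^{1.5})$ \cite{CKT23a} & $O(n^{1+\gamma})$ & $\Omega(n)$\\\hline
\end{tabular}
\caption{Queries needed to estimate the TSP cost to within a factor below $2$.}\label{tab}
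\end{table}

\subsection{Technical Overview}

\subsubsection{Overview of Algorithmic Techniques}

It is enough to certify $\TSP\ge(1+\Omega(1))\MST$ whenever $\TSP$ is close to $2\,\MST$. In that case, the cover advantage argument of \cite{CKT23a} shows that the metric nearly dominates the distances in its MST, once a light set of tree edges is contracted. This is also the starting point of \cite{AB26}, where such a tree is called a dominated shortening. With that paper we also share the use of a sequence of nets, of the cut relaxation on small pieces, and of a matching step. They build their nets explicitly. We keep ours implicit, using the density-based sampling that Mahabadi, Roghani, Tarnawski and Vakilian \cite{MRTV26} use for Steiner trees. We then look for two kinds of certificate.

\paragraph{Branching at one scale.} In a star, many clusters of points cannot find two nearby clusters to serve as their tour neighbors. We count such clusters using random greedy matchings, in the spirit of \cite{BRRS24}. Recognizing a single cluster costs $\tO(n)$ queries, so we first reduce degrees to $\tO(\sqrt n)$. We do this with two samples, in a way that resembles the container argument of \cite{KW82}. This certificate is the only source of the exponent $1.5$.

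\paragraph{Hanging subtrees.} If there is little branching, the MST of a net can be cut at low cost into small pieces that are discoverable locally. We show that the cut relaxations of the pieces together pay for the whole tree, and pay an extra constant fraction for the subtrees that hang off the next coarser net.

\subsubsection{Overview of Lower Bound Techniques}

In our instances, a tour is cheap only if certain points are joined by a sparse set of short edges. Each such edge is hidden among about $n^{1/4}$ others. To equalize degrees we add clusters of near-duplicate points, a device used for Steiner trees in \cite{CKT23b}. Their sizes are chosen by moment matching, as in \cite{RRSS09,MRTV26}. Following \cite{ABRR25}, all short edges are drawn from a random graph that is independent of the hidden labels. We show that the two distributions have exactly equal likelihoods unless a hidden edge has both ends of degree at least $3$ in a certain core of the explored graph. With $n^{1.25-\gamma}$ queries the core has too few such edges.

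\subsection{Organization}

Section~\ref{sec:rigid} proves three lemmas about trees. Part I proves Theorems~\ref{thm:general} and~\ref{thm:special}. Part II, which can be read on its own, proves Theorem~\ref{thm:lower}.

\section{Rigid Trees and Branching}\label{sec:rigid}

Let $(V,d)$ be the metric, and put $M=\MST(V)$ and $\TSP=\TSP(V)$. Every $U\subseteq V$ has $\MST(U)\le\TSP(U)\le\TSP\le2M$. The \emph{covering radius} of $U$ is $\max_{v\in V}d(v,U)$. The \emph{$r$-clusters} of $U$ are the components of the graph joining its points at distance at most $r$. Their number is $c_U(r)$, and $c=c_V$. A subscript $t$ refers to the metric $d_t=\min(d,t)$, so that
\[
\MST_t(U)=\int_0^t(c_U(r)-1)\,dr .
\]
In a tree $T$, we write $w$ for edge lengths, $P_{uv}$ for the path from $u$ to $v$, and $T[Y]$ for the smallest subtree containing $Y$. For an edge set $D$, $w_t(D)=\sum_{f\in D}\min(w(f),t)$.

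\begin{observation}\label{obs:tail}
If $U$ has covering radius $\rho$, then $c(r)\le c_U(r)$ for $r\ge\rho$, and $c_U(r+2\rho)\le c(r)$ for all $r$. If $\rho=o(t)$, then $\MST_t(U)-\MST_t(V)=\MST(U)-M\pm o(M)$.
\end{observation}
\begin{proof}
For $r\ge\rho$, every $r$-cluster of $V$ meets $U$. Moving the points of a chain into $U$ lengthens each step by at most $2\rho$. This gives the two inequalities. By them, the integrals of $c_U-1$ and $c-1$ over $(t,\infty)$ differ by at most $2\rho M/(t-2\rho)$.
\end{proof}

\begin{definition}
Let $T$ be an MST of $U$, let $C\subseteq E(T)$, and let $\sigma\le1/100$. The pair $(T,C)$ is \emph{$\sigma$-rigid} if $d(u,v)\ge(1-\sigma)\,w(P_{uv}\setminus C)$ for all $u,v\in U$.
\end{definition}

\begin{lemma}\label{lem:rigid}
Let $\sigma\le1/100$. If $\TSP(U)\ge2\,\MST(U)-3\sigma^2M$, then every MST $T$ of $U$ belongs to a $\sigma$-rigid pair $(T,C)$ with $w(C)\le6\sigma M$.
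\end{lemma}
\begin{proof}
Start with $C=\emptyset$. While some pair $u,v$ violates rigidity, add $P_{uv}$ to $C$. The set $E'$ of pairs used satisfies $d(E')\le(1-\sigma)w(C)$. The cover advantage lemma \cite[Section 2]{CKT23a} states that if $C$ is the union of the tree paths of the pairs in $E'$, then $\TSP(U)\le2w(T)-\frac12(w(C)-d(E'))$. Hence $\sigma w(C)/2\le3\sigma^2M$.
\end{proof}

\begin{definition}
Let $T$ be an MST of $U$. The forest $\Phi_r$ has the $r$-clusters of $U$ as vertices, and the edges of $T$ with length in $(r,1.5r]$ as edges. The \emph{branching} at scale $r$ is $\br(r)=\sum_A(\deg_{\Phi_r}A-2)^+$.
\end{definition}

Since $\Phi_r$ has $c_U(1.5r)$ components,
\begin{equation}\label{eq:leaves}
\sum_A(2-\deg_{\Phi_r}A)^+=2c_U(1.5r)+\br(r).
\end{equation}

The next lemma says that, without branching, few edges are close to a small set at their own scale. Fix $t$. For $D\subseteq E(T)$ and $Y\subseteq U$, let $\near(D,Y)$ consist of the edges $f$ of $T$ with $w(f)\le t/2$ that have an endpoint joined to $Y$ by a tree path $P$ with $w(P\setminus D)\le1.05\,w(f)$.

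\begin{lemma}\label{lem:near}
$w(\near(D,Y))=O\big(|Y|t+w_t(D)+\int_0^t\br(r)\,dr\big)$.
\end{lemma}
\begin{proof}
Let $Y_r$ be the set of $r$-clusters that contain a point of $Y$ or an endpoint of an edge of $D$ longer than $r$. Then $\int_0^t|Y_r|\,dr\le|Y|t+2w_t(D)$.

Take $f\in\near(D,Y)$ and $r\in[w(f)/1.4,\,w(f))$, so that $f$ is an edge of $\Phi_r$. Follow $P$ until it first enters a cluster of $Y_r$. The edges longer than $r$ used so far are outside $D$ and have total length at most $1.47r$. So there is at most one of them, and it belongs to $\Phi_r$. Thus $f$ is incident to a cluster that is in $Y_r$ or adjacent to $Y_r$ in $\Phi_r$.

Any $q$ clusters have total degree at most $2q+\br(r)$. Applying this twice, at most $6|Y_r|+3\br(r)$ edges $f$ qualify at scale $r$. Now integrate over $r$.
\end{proof}

The last lemma bounds a cut relaxation on a tree. Let $T$ be a tree on $U$ with edge weights $y\in[0,t/2]$ and distances $\dist_y$. Let $\partial\subseteq U$ be a nonempty set whose points form at most $\beta$ classes under $\dist_y=0$. Let $T^\circ$ be a subtree that contains $\partial$ and is within distance $t/4$ of every vertex. Edges outside $T^\circ$ are \emph{hanging}. A hanging edge $f$ is \emph{far} if its endpoint closer to $T^\circ$ has distance at least $y_f$ from $\partial$. We write $\delta(A)$ for the set of pairs with exactly one point in $A$.

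\begin{lemma}\label{lem:LP}
Let $x$ and $z$ be nonnegative weights on the pairs and the points of $U$, such that $\varphi(A):=x(\delta(A))+z(A)\ge2$ for every nonempty $A\subseteq U$. Then
\[
\sum_{uv}x_{uv}\min(t,\dist_y(u,v))+\frac12\sum_vz_v\min(t,\dist_y(v,\partial))\ \ge\ y(T)-\beta t+\frac14\,y(\text{far edges}).
\]
\end{lemma}
\begin{proof}
Let $\pi$ be the projection onto $T^\circ$. For a hanging edge $f$, let $A_f$ be the set it separates from $T^\circ$. The hanging part of any path has weight at most $t/2$. So the left side is at least $\sum_fy_fc_f+\int_0^{t/2}b(\theta)\,d\theta$, where $f$ ranges over hanging edges and
\begin{align*}
c_f&=x(\delta(A_f))+\tfrac12z(A_f),\\
b(\theta)&=x\{uv:\dist_y(\pi u,\pi v)>\theta\}+\tfrac12z\{v:\dist_y(\pi v,\partial)>\theta\}.
\end{align*}

Call $f$ \emph{loose} if $x(\delta(A_f))\le1/2$, in which case $z(A_f)\ge3/2$. Let $\mathcal L$ be the set of loose edges with no loose edge below them. Their sets $A_f$ are disjoint. Suppose that $A$ contains $\ell$ of these sets, and that the remainder $A'$ is nonempty. Then
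\begin{equation}\label{eq:loose}
\varphi(A)\ge\varphi(A')+\ell\,(3/2-1/2)\ge2+\ell .
\end{equation}

Note that $c_f=\frac12\varphi(A_f)+\frac12x(\delta(A_f))\ge1$. If $f\notin\mathcal L$ has $\ell$ members of $\mathcal L$ below it, then $c_f\ge5/4+\ell/4$. For $\ell=0$ this holds because $f$ is not loose, and for $\ell\ge1$ it follows from \eqref{eq:loose}.

Now fix $\theta$ and delete from $T^\circ$ the edges with $y_f>\theta$. At least $|\{f\in T^\circ:y_f>\theta\}|-\beta$ components $K$ avoid $\partial$. Each contributes at least $\frac12\varphi(\pi^{-1}K)$ to $b(\theta)$, and \eqref{eq:loose} applies to $\pi^{-1}K$. An edge $f\in\mathcal L$ that projects into any other component, at distance more than $\theta$ from $\partial$, contributes $\frac12z(A_f)\ge3/4$. Therefore
\[
b(\theta)\ge|\{f\in T^\circ:y_f>\theta\}|-\beta+\tfrac12|\{f\in\mathcal L:\dist_y(\pi f,\partial)>\theta\}|.
\]

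Summing up, we get $y(T)-\beta t$ plus a surplus. Each hanging edge $f\notin\mathcal L$ adds $y_f/4$ to the surplus. Each $f\in\mathcal L$ adds a quarter of the weight of the hanging path above it, and also $\frac12\min(t/2,\dist_y(\pi f,\partial))$. If $f$ is far, these two terms sum to at least $y_f/4$.
\end{proof}

\part{Query Algorithms}

Throughout this part $\gamma>0$ is a small constant and $n$ is large. ``With high probability'' (w.h.p.) means with probability $1-n^{-C}$ for a large constant $C$. Constants in $O(\cdot)$ terms that bound errors are universal.

\section{Preliminaries}

\begin{fact}[\cite{CS09}]\label{fact:CS}
The MST cost of an $n$-point metric can be estimated w.h.p.\ to within a factor $1+\eps$ using $\tO(n/\eps^{O(1)})$ queries and time.
\end{fact}

We use this with $\eps=1/\log n$, for $d$ and for the metrics $d_t$. Replacing $M$ by its estimate changes only constants and $o(M)$ terms below, so we treat $M$ as known.

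Give the edges of a graph independent uniform ranks, and consider the greedy matching built in rank order. The \emph{local oracle} decides whether a vertex is matched by examining its edges in rank order until it finds a matching edge. To examine an edge reached from one endpoint, it recursively examines the lower-ranked edges at the other endpoint in the same way. Answers are cached.

\begin{fact}[{\cite[Lemma 3.8]{Beh21}}]\label{fact:Beh}
In an $n$-vertex graph, for every edge $e$, the expected number of starting vertices from which the local oracle examines $e$ is $O(\log n)$.
\end{fact}

We next describe implicit nets. Essentially the same sampling appears in \cite{MRTV26}.

\begin{lemma}\label{lem:net}
There are random sets $N(\rho)\subseteq V$, decreasing in $\rho$, such that for each $\rho\le M$, w.h.p.:
\begin{enumerate}
\item[(a)] $N(\rho)$ has covering radius at most $\rho$ and size $O((M/\rho)\log^2n)$;
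\item[(b)] membership of $v$ is decided with $\kappa_v$ queries, where $\sum_v\kappa_v=\tO(nM/\rho)$;
\item[(c)] for all $v$ and $q$, the $q$ points of $N(\rho)$ nearest to $v$ can be listed with $\tO(nq)$ queries.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L$ be a large multiple of $\log n$, and let $\rho'=\rho/\lceil\log_2n\rceil$. Every $v$ draws its own random ordering of $V$. Put $v$ in $N(\rho)$ if it is among the first $L$ points of the ball $B(v,\rho')$ in this ordering. These events are independent, with probabilities $p_v=\min(1,L/|B(v,\rho')|)$. Scanning the ordering decides membership, w.h.p.\ after $\kappa_v=O(np_v)$ queries.

Cutting an optimal tour splits $V$ into $O(M/\rho')$ sets of diameter at most $\rho'$. Each has total probability at most $L$. This gives (b) and the size bound.

For every $v$, some $i<\lceil\log_2n\rceil$ has $|B(v,(i+1)\rho')|\le2|B(v,i\rho')|$. Every $u\in B(v,i\rho')$ then has $p_u\ge\min(1,L/(2|B(v,i\rho')|))$. So this ball meets $N(\rho)$ w.h.p.

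For (c), sort $V$ by distance from $v$ and test the points in that order. By the Chernoff bound, w.h.p.\ every prefix of every such order that has fewer than $q$ net points has total probability $O(q+\log n)$.
\end{proof}

\section{Subroutine I: Detecting Branching}\label{sec:one}

\begin{lemma}\label{lem:one}
Let $k$ be a constant and let $M/(n\log^3n)\le\lambda<t=O(Mn^{-\gamma})$. With $\tO(n^{1.5})$ expected queries we can compute a number $Z$ such that w.h.p.:
\begin{enumerate}
\item[(i)] $Z\le8(\TSP-M)+o(M)$;
\item[(ii)] for any fixed rigid pair $(T,C)$ on a set $U$ of covering radius at most $\lambda/\log n$,
\[
Z\ge\int_\lambda^t\br(r)\,dr-O\big(k\,w(C)+M/k\big)-o(M).
\]
\end{enumerate}
\end{lemma}

\subsection{Parts and Loads}

Fix a scale $r\in[\lambda,t]$, and put $\xi=1/\log n$ and $\Lambda=\log^6n$. Let $N=N(\xi r/2)$, and let $m=\Theta((M/r)\log^3n)$ be the bound on $|N|$ from Lemma~\ref{lem:net}. Then $n^{\Omega(1)}\le m\le\tO(n)$ and $\int_\lambda^t(m/\Lambda)\,dr=o(M)$.

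Partition $N$ into its $r$-clusters, and let every other point join its nearest net point. Call the resulting sets \emph{parts}. Two parts are \emph{adjacent} if they have net points within distance $(1.5+\xi)r$. We have:
\begin{itemize}
\item[(P1)] Points within distance $(1-\xi)r$ lie in the same part, and each part lies in one $r$-cluster of $V$.
\item[(P2)] Distinct parts with points within distance $1.5r$ are adjacent. Adjacent parts have points within distance $(1.5+\xi)r$.
\end{itemize}

Let $X$ be a set of parts, to be chosen later. Give each edge of the adjacency graph on the parts outside $X$ a uniform color in $[k]$ and a uniform rank. Build the greedy matching of each color. The \emph{load} $\ell(A)$ is the number of colors in which $A$ is matched. Define
\[
g(A)=\E\Big[(2-\ell(A))^+-\frac4k(\ell(A)+1)\Big],\qquad
\Psi(r)=\sum_{A\notin X}g(A)-2|X|-2c(1.5r).
\]
Let $h(r)$ be the number of edges longer than $r$ in a fixed optimal tour. Then $h(r)\ge c(r)-1$ and $\int_0^\infty h=\TSP$.

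\begin{claim}\label{cl:sound}
For every $X$,
\[
\Psi(r)\le2\big(h(1.5r)-c(1.5r)+1\big)+6\big(h((1-\xi)r)-c(r)+1\big)+4 .
\]
\end{claim}
\begin{proof}
Both brackets are nonnegative, so we may assume that there are at least three parts. Let $b$ be the number of visits the tour makes to parts, minus the number of parts. By (P1), $b\le h((1-\xi)r)-c(r)$. At most $b$ parts are visited more than once, and at most $4b$ tour edges cross their boundaries.

Keep the tour edges of length at most $1.5r$ that join two parts outside $X$, each visited once. By (P2), they give a subgraph $H$ of the adjacency graph, of maximum degree at most $2$. Counting the edges that were not kept,
\[
\sum_{A\notin X}(2-\deg_HA)\le2h(1.5r)+6b+2|X| .
\]

Consider an edge $AB$ of $H$. In the graph without this edge, $A$ is matched in at most $\ell(A)+1$ colors, and $B$ in at most $\ell(B)+1$. The color of $AB$ is independent of these two sets of colors. If it avoids both, then $AB$ enters its matching. So $AB$ is left out with probability at most $\E[\ell(A)+\ell(B)+2]/k$. Each edge left out raises $\sum_A(2-\ell(A))^+$ by at most $2$. It follows that $\sum_{A\notin X}g(A)\le\sum_{A\notin X}(2-\deg_HA)$.
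\end{proof}

Now let $(T,C)$ and $U$ be as in (ii). Call an edge of $T$ \emph{bad} if it is in $C$ and longer than $r$, or if its length lies in
\[
\big((1-\xi)r,\,(1+2\xi)r\big]\cup\big(1.5r,\,(1.5+3\xi)r\big].
\]
Let $a=a(r)$ be the number of bad edges. Then $\int a(r)\,dr\le w(C)+o(M)$. A part is \emph{clean} if it contains no endpoint of a bad edge. At most $2a$ parts are not clean.

\begin{claim}\label{cl:complete}
Each clean part meets $U$ in exactly one $r$-cluster of $U$, and all but $2a$ clusters arise in this way. Adjacent clean parts are adjacent in $\Phi_r$. Moreover,
\[
\Psi(r)\ge\br(r)-O\big(ka+c_U(r)/k+|X|\big).
\]
\end{claim}
\begin{proof}
Every point has a point of $U$ within distance $\xi r$, which lies in the same part. By (P1), the trace of a part on $U$ is a union of $(1-\xi)r$-clusters and lies in one $(1+2\xi)r$-cluster. A cluster with no endpoint of a bad edge is the same set at all three thresholds. This proves the first sentence.

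Adjacent clean parts contain points $u,v\in U$ with $d(u,v)\le(1.5+3\xi)r$. The path $P_{uv}$ leaves the first cluster and enters the second by edges that are longer than $r$ and outside $C$. If these edges were distinct, rigidity would give $d(u,v)>2(1-\sigma)r$. So they are one edge. It has length at most $d(u,v)$, since $T$ is an MST. It is not bad, so it belongs to $\Phi_r$.

At most $2ka$ matching edges touch parts that are not clean, and all other matching edges lie in $\Phi_r$. By \eqref{eq:leaves},
\[
\sum_{A\notin X}(2-\ell(A))^+\ge2c_U(1.5r)+\br(r)-O(ka+|X|),
\qquad
\sum_{A\notin X}(\ell(A)+1)=O(c_U(r)+ka).
\]
Finally, $c_U(1.5r)\ge c(1.5r)$ by Observation~\ref{obs:tail}.
\end{proof}

\subsection{Reducing the Degrees}

A part is \emph{small} if it has at most $\Lambda$ net points. At most $m/\Lambda$ parts are not small. By Lemma~\ref{lem:net}(c), with $\tO(n)$ queries a search from a net point either lists the net points of its part or finds that the part is not small.

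We can therefore sample small parts independently at any rate $q$. Select each point with probability $q$, and keep it if it is the least-indexed net point of a small part. By Lemma~\ref{lem:net}(b), the expected cost is $\tO(qnm)$.

For a set $Y$ of small parts, let $\Gamma[Y]$ be the set of small parts that are in $Y$ or adjacent to a member of $Y$. Put $p=m^{-1/2}$.

\paragraph{Algorithm.}
\begin{enumerate}
\item Draw independent samples $S_0,S_1,S_2$ of small parts at rates $\Lambda p$, $p$ and $p/\Lambda$.
\item Choose $J\subseteq S_1$ minimizing $F(J)=|S_1\setminus J|/p+|\Gamma[J]\cap S_0|/(\Lambda p)$. Call a small part \emph{open} if it is outside $\Gamma[J]$.
\item Let $I$ be the set of open parts in $S_2$. Query all distances from their net points. Call a point \emph{blocked} if it is within distance $(1.5+\xi)r$ of one of these net points.
\item Let $X$ consist of $\Gamma[J]$, $\Gamma[I]$, and the parts that are not small.
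\end{enumerate}
This takes $\tO(n\sqrt m)$ expected queries. Afterwards, we can test whether a listed small part is in $X$ with $\tO(\sqrt m)$ queries. Parts outside $X$ are open and have no blocked net point.

\begin{claim}\label{cl:X}
W.h.p., every unblocked point is within distance $(1.5+\xi)r$ of the net points of only $\tO(\sqrt m)$ open parts. In the setting of (ii), w.h.p.\ $|X|=O(a+m/\Lambda)$.
\end{claim}
\begin{proof}
The sample $S_2$ is independent of $J$. So a point close to $C(\Lambda/p)\log n$ open parts, for a large constant $C$, is blocked w.h.p.

A sample at rate $q$ contains at most $q|Y|/2$ members of a fixed set $Y$ with probability at most $e^{-q|Y|/8}$. W.h.p.\ $|S_1|=O(\sqrt m)$ and $|S_2|=O(\sqrt m/\Lambda)$. Union bounds over all subsets of $S_1$, and over all subsets of $S_2$, give
\[
|\Gamma[J]|\le\frac{2|\Gamma[J]\cap S_0|}{\Lambda p}+O(m/\Lambda),\qquad
|\Gamma[I]|\le\frac{2|\Gamma[I]\cap S_1|}{p}+O(m/\Lambda).
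\]
The parts in $I$ are open, so $\Gamma[I]\cap J=\emptyset$. Hence $|X|\le2F(J)+O(m/\Lambda)$.

Let $J^*$ consist of the clean parts in $S_1$ whose degree in $\Phi_r$ is at most $\Lambda$. Only $O(a+m/\Lambda)$ parts fail these two conditions. By Claim~\ref{cl:complete}, $|\Gamma[J^*]|\le2a+(\Lambda+1)|S_1|=O(a+m/\Lambda)$. The Chernoff bound now gives $F(J)\le F(J^*)=O(a+m/\Lambda)$.
\end{proof}

\subsection{Completing the Proof of Lemma~\ref{lem:one}}\label{sec:slots}

\paragraph{Computing loads.} A \emph{slot} of a part $A\notin X$ is a pair $(u,v)$, where $u$ is a net point of $A$ and $v$ is an unblocked point within distance $(1.5+\xi)r$ of $u$. The slots of $A$ can be listed with $\Lambda n$ queries.

Give every unordered pair of points a random color and rank. Represent each edge $AB$ outside $X$ by the lexicographically first pair of net points that witnesses the adjacency. This pair is a slot of both $A$ and $B$. Call such slots \emph{genuine}.

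We run the local oracle of each color on slots, skipping those that turn out not to be genuine. Testing $(u,v)$, and listing the slots of the part of $v$ if necessary, costs $\kappa_v$ queries, plus $\tO(n)$ if $v\in N$. These costs sum to $\tO(nm)$ over all $v$.

Every slot is examined from $O(\log n)$ starting parts in expectation. For a genuine slot this is Fact~\ref{fact:Beh}. For any other slot, add it to the graph of its color as a pendant edge. The runs with and without this edge coincide until it is first examined, so Fact~\ref{fact:Beh} applies again.

By Claim~\ref{cl:X}, each $v$ is the second point of $\tO(\sqrt m)$ slots. So computing the loads of all parts, one part at a time, would take $\tO(nm^{1.5})$ expected queries.

\paragraph{Estimating the integral.} Sample small parts at rate $\Lambda^3/m$, and compute the load of each one outside $X$ with fresh colors and ranks. This costs $\tO(n\sqrt m)$ expected queries. There are at most $m$ terms, each $O(1)$. So w.h.p.\ we obtain $\Psi(r)+2c(1.5r)$ up to an additive $O(m/\Lambda)$.

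Repeat this for polylogarithmically many scales $r$, drawn from $[\lambda,t]$ with density $1/(r\ln(t/\lambda))$. Average the estimates after multiplying each by $r\ln(t/\lambda)$. To get $Z$, subtract an estimate of $2\int_\lambda^tc(1.5r)\,dr$. Fact~\ref{fact:CS} provides one with error $o(M)$, because this integral equals $\frac43(\MST_{1.5t}(V)-\MST_{1.5\lambda}(V))+2(t-\lambda)$.

Claims~\ref{cl:sound}--\ref{cl:X} place each estimate between two fixed functions of $r$, each of absolute value $O(m)=\tO(M/r)$. By Hoeffding's inequality, $Z$ lies within $o(M)$ of the range between the integrals of the corresponding bounds on $\Psi$. The upper bound integrates to at most
\[
\tfrac43(\TSP-M)+6\big(\TSP/(1-\xi)-M\big)+4t,
\]
which gives (i). The lower bound integrates to (ii). \qed

\section{Subroutine II: Detecting Hanging Subtrees}

\begin{lemma}\label{lem:two}
Let $U=N(\rho)$, or let $U=V$ and $\rho=M/n$. Suppose that $\rho\le t=O(n^{2\gamma}\rho)$ and $t=O(Mn^{-\gamma})$. Let $T$ be the MST of $U$, with ties broken by index, and put $\Delta=\MST_t(U)-\MST_t(V)$. With $n^{1+O(\gamma)}$ expected queries we can compute a number $Z$ such that w.h.p.:
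\begin{enumerate}
\item[(i)] $\Delta-o(M)\le Z\le\TSP-M+o(M)$;
\item[(ii)] if $(T,C)$ is $\sigma$-rigid, $w(C)\le6\sigma M$, at most $8\sigma M/t$ edges of $T$ are longer than $t/2$, and $U'\subseteq U$ has covering radius at most $t/4$, then
\[
Z\ge\Delta+\frac{2\,\MST(U)-\TSP(U')}8-O\Big(\sigma M+\int_0^t\br(r)\,dr\Big)-o(M).
\]
\end{enumerate}
\end{lemma}

\paragraph{Pieces.} We may assume $|U|\ge2$, since otherwise $Z=-\MST_t(V)$ can be estimated and has both properties. Let $s=\lceil n^{3\gamma}\rceil$. The set $R$ of \emph{roots} contains one fixed point of $U$, and each other point of $U$ with probability $(\log^2n)/s$. W.h.p.\ $(|R|+|U|/s)\,t=o(M)$.

Let $F\subseteq T$ be the MST obtained after contracting $R$. It gives every other point a parent, and $|T\setminus F|=|R|-1$. W.h.p., for every $u\in U$, there is a root among the $s$ nearest points to $u$, and among the first $s$ points reached by Prim's algorithm from $u$. Until it reaches a root, Prim's algorithm uses only edges of $F$. So $F$ has depth at most $s$, and by Lemma~\ref{lem:net}(c) a parent can be found with $\tO(ns^2)$ queries.

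The edge from $v$ to its parent $u$ is \emph{tight} if $d(u,v)<d(u,R)$. A point has at most $s$ tight children, and they can be listed by finding the parents of its $s$ nearest points. A point is \emph{large} if more than $s$ points lie below it along tight edges. We \emph{cut} the following edges of $T$:
\begin{enumerate}
\item[(a)] the edges outside $F$;
\item[(b)] the edges of $F$ that are not tight;
\item[(c)] each tight edge from a large point to a parent that has another large tight child.
\end{enumerate}
The remaining components are the \emph{pieces}. Each root is a piece by itself.

The large points and the tight edges between them form a forest with at most $|U|/s$ leaves. So there are at most $2|U|/s$ edges of type (c). The large points of a piece form a vertical path, so a piece has $O(s^3)$ points. The piece containing a given point can therefore be found with $ns^{O(1)}$ queries.

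\paragraph{Algorithm.} For a piece $S$, let $\mathsf{LP}(S)$ be the minimum of
\[
\sum_{uv\subseteq S}d_t(u,v)\,x_{uv}+\frac12\sum_{v\in S}d_t(v,U\setminus S)\,z_v
\]
over $x,z\ge0$ supported in $S$ with $x(\delta(A))+z(A)\ge2$ for every nonempty $A\subseteq S$. The coefficients can be found with $ns^{O(1)}$ queries, and $\mathsf{LP}(S)\le t|S|$.

Both $w_t(F)$ and $\sum_S\mathsf{LP}(S)$ are sums over $U$ of locally computable terms in $[0,t]$. Both are at most $2M$, as shown below. Sampling points at rate $(t/M)\log^4n$ estimates them to within $o(M)$, using $n^{1+O(\gamma)}$ expected queries. We return the larger estimate minus an estimate of $\MST_t(V)$.

\paragraph{Proof of (i).} A tour of $U$ gives a feasible solution for every piece: $x$ records its edges inside the piece, and $z$ counts its edges leaving the piece. So $\sum_S\mathsf{LP}(S)\le\TSP_t(U)$. Also
\[
\MST_t(U)-|R|t\le w_t(F)\le\TSP_t(U)\le\TSP_t(V).
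\]
Truncation at $t$ shortens an optimal tour by $\int_t^\infty h\ge M-\MST_t(V)$. Hence $\TSP_t(V)-\MST_t(V)\le\TSP-M$, and (i) follows.

\paragraph{Proof of (ii).} We will apply Lemma~\ref{lem:LP}. Put $\mathcal E=\sigma M+\int_0^t\br+o(M)$. Call an edge of $T$ \emph{long} if it is longer than $t/2$. Let $R^+$ consist of $R$ and the endpoints of all edges that are long or of type (a) or (c). Then $|R^+|t=O(\mathcal E)$.

Let $f$ be an edge of type (b) that is not long, with parent endpoint $u$. Then $d(u,R)\le w(f)$. By rigidity, the tree path $P_f$ from $u$ to its nearest root has $w(P_f\setminus C)\le1.05\,w(f)$. So $f\in\near(C,R)$. Let $C'$ consist of $C$, the long edges, and all these edges $f$ and paths $P_f$. By Lemma~\ref{lem:near}, $w_t(C')=O(\mathcal E)$.

Let $y^0$ equal $(1-\sigma)w$ outside $C$ and $0$ on $C$. Define $y$ in the same way from $C'$. Then $y\le t/2$, $\dist_y\le\dist_{y^0}\le d$, and $y(T)\ge\MST_t(U)-O(\mathcal E)$.

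Let $\partial$ consist of $R^+$ and the endpoints of all cut edges. Each point of $\partial$ is at $y$-distance $0$ from $R^+$, so we can take $\beta=|R^+|$. Let $T^\circ=T[U'\cup\partial]$. Every point is within $y$-distance $t/4$ of it.

The optimal solutions of the pieces together satisfy the constraints of Lemma~\ref{lem:LP}. A tree path that leaves a piece passes through $\partial$, so $d(v,U\setminus S)\ge\dist_y(v,\partial)$ for $v\in S$. Therefore
\[
\sum_S\mathsf{LP}(S)\ge\MST_t(U)+\tfrac14\,y(\text{far edges})-O(\mathcal E).
\]

It remains to weigh the far edges. A tour of $U'$ crosses each edge of $T[U']$ at least twice, so $y^0(T[U'])\le\TSP(U')/2$. Hence the edges outside $T[U']$ have $y^0$-weight at least $\MST(U)-\TSP(U')/2-O(\sigma M)$. Each of them has $y^0$-weight at most $t/4$, so passing from $y^0$ to $y$ loses at most $w_t(C')$. Passing from $T[U']$ to $T^\circ$ loses at most $\beta t/4$.

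Finally, a hanging edge with $y_f>0$ that is not far lies in $\near(C',R^+)$. By Lemma~\ref{lem:near}, these edges weigh $O(\mathcal E)$. So the far edges weigh at least $\MST(U)-\TSP(U')/2-O(\mathcal E)$. This completes the proof of Lemma~\ref{lem:two}. \qed

\section{The Main Algorithm and its Analysis}

\paragraph{Parameters.} Let $\gamma=1/(j_*+1)$ for an integer $j_*$. Put $\rho_j=Mn^{j\gamma-1}$, $U_{-1}=U_0=V$, and $U_j=N(\rho_j)$ for $1\le j\le j_*$. These sets are nested. Let $\eps_{j_*}$ be a sufficiently small universal constant, and for $j<j_*$ put
\[
\eps_j=\eps_{j+1}^5,\qquad\sigma_j=\eps_j^{1/2},\qquad k_j=\lceil\sigma_j^{-1/2}\rceil,\qquad\lambda_j=\rho_j/\log^3n .
\]

\paragraph{Algorithm.}
\begin{enumerate}
\item List the $\tO(n^\gamma)$ points of $U_{j_*}$ and compute a $3/2$-approximate tour of them \cite{Chr76}. Record two thirds of its cost, minus $M$.
\item For each $0\le j<j_*$ and each $t=2^i\rho_{j+1}$ with $2\le i\le2+1/\sigma_j$, run Lemma~\ref{lem:one} with $(k_j,\lambda_j,t)$ and Lemma~\ref{lem:two} with $(U_{j-1},t)$. Record both outputs.
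\item Let $Z$ be the largest recorded value, and let $\bar M=(1+o(1))M$ be an upper estimate of $M$. Return $2\bar M$ if $Z\ge\eps_0M/2$, and $(2-\eps_0)\bar M$ otherwise.
\end{enumerate}

\paragraph{Proof of Correctness.} W.h.p.\ every recorded value is at most $8(\TSP-M)+o(M)$. So $Z\ge\eps_0M/2$ implies $\TSP\ge(1+\eps_0/17)M$. Together with the next claim, this shows that the output is a $(2-\eps_0/10)$-approximation.

\begin{claim}
If $\TSP\ge(2-\eps_0)M$, then w.h.p.\ $Z\ge\eps_0M-o(M)$.
\end{claim}
\begin{proof}
Let $j$ be the largest index with $\TSP(U_j)\ge(2-\eps_j)M$. If $j=j_*$, Step 1 records at least $M/4$. Otherwise, put $U=U_{j-1}$, $U'=U_{j+1}$, $\sigma=\sigma_j$ and $\lambda=\lambda_j$, and let $T$ be the MST of $U$. Then
\[
\TSP(U)\ge(2-\eps_j)M,\qquad\MST(U)\ge(1-\eps_j/2)M,\qquad\TSP(U')<(2-\eps_{j+1})M .
\]
For every $t$ tried at level $j$, Observation~\ref{obs:tail} gives $\Delta=\MST(U)-M\pm o(M)$.

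\textbf{Case 1.} $\MST(U)>(1+\eps_j)M$. Then Lemma~\ref{lem:two}(i) gives $Z\ge\eps_jM-o(M)$.

\textbf{Case 2.} $\MST(U)\le(1+\eps_j)M$. Lemma~\ref{lem:rigid} gives a $\sigma$-rigid pair $(T,C)$ with $w(C)\le6\sigma M$.

Summed over the values of $t$ tried, the quantity $t\cdot|\{f\in T:w(f)>t/2\}|$ is at most $4w(T)\le8M$. So for one of these values it is at most $8\sigma M$. Fix this $t$ and put $I=\int_0^t\br$. By Lemma~\ref{lem:two}(ii), one recorded value satisfies
\[
Z_2\ge\eps_{j+1}M/8-K(\sigma M+I)-o(M)
\]
for a universal constant $K$.

We next show that scales below $\lambda$ contribute little to $I$. The number $\br(r)$ is at most the number of leaves of the tree obtained from $T$ by contracting the $r$-clusters. Each such leaf contains a point of $U_j$, or is attached by an edge outside $T[U_j]$ that is longer than $r$. Since $w(T[U_j])\ge\TSP(U_j)/2$,
\[
\int_0^\lambda\br\le\lambda|U_j|+w(T)-w(T[U_j])\le1.5\,\eps_jM+o(M).
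\]
The covering radius of $U$ is at most $\lambda/\log n$. So by Lemma~\ref{lem:one}(ii), another recorded value satisfies $Z_1\ge I-O(\sqrt\sigma M)-o(M)$.

As $\sqrt\sigma=\eps_{j+1}^{5/4}$ and $\eps_{j+1}$ is small, $Z_2+KZ_1\ge\eps_{j+1}M/10$. Hence $Z\ge\eps_{j+1}M/(10K+10)\ge\eps_0M$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:general}.} The algorithm makes $\tO(n^{1.5})+n^{1+O(\gamma)}$ expected queries. Take $\gamma$ to be a small universal constant, and abort at ten times this bound. \qed

With unit-cost arithmetic, the running time is also $\tO(n^{1.5})$. Random orderings and ranks are generated only when needed. Choosing $J$ is a weighted bipartite vertex cover problem on $\tO(\sqrt n)$ vertices. Each program $\mathsf{LP}(S)$ has $n^{O(\gamma)}$ variables, has a minimum-cut separation oracle, and is needed only to additive accuracy $M/n^2$.

\paragraph{Proof of Theorem~\ref{thm:special}.} It suffices to implement Lemma~\ref{lem:one} with $\tO(n)$ queries, and then rescale $\gamma$.

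Suppose that an MST of $V$ is given. Take the parts to be the $r$-clusters of $V$. Take $N$ to be a $(\xi r/2)$-net of the tree metric of size at most $m$. Both are known without further queries, and (P1) and (P2) hold. Let $X$ be the set of parts that are not small. Then $|X|\le m/\Lambda$, so Claim~\ref{cl:X} is not needed.

Let the slots of a part be all pairs $(u,v)$ with $u$ one of its net points and $v\in N$. Listing them is free, and testing one costs at most $\Lambda^2$ queries. There are at most $m^2$ slots. So the argument of Section~\ref{sec:slots}, with sampling rate $\Lambda^3/m$, now uses $\tO(m)=\tO(n)$ expected queries.

In the weight-$1$ setting the clusters are again known. For $r<1$ they are single points, and we take $N=V$. For $r\ge1$ there is one cluster, and we put it in $X$.

For the lower bound, take a star with unit edges whose leaves are at distance $2$ from one another. Compare it with the same metric after the edges of a random cycle through all leaves are shortened to $1$. The star is an MST of both, and the TSP costs are $2n-2$ and $n$. With $o(n)$ queries, a cycle edge is found with probability $o(1)$. \qed

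\part{Query Lower Bound}

In this part we prove Theorem~\ref{thm:lower}. The notation is independent of Part I.

\section{The Hard Distributions}

Fix $\eps,\gamma\in(0,1/4)$. Let $\eta$ be a constant that is small in terms of $\eps$, and let $k=\lceil2/\gamma\rceil$.

\paragraph{Labels.} By Lagrange interpolation there are numbers $\ell_1,\dots,\ell_k$ with $q(0)=\sum_i\ell_i\,q(1/i)$ for every polynomial $q$ of degree less than $k$. A \emph{label} carries three numbers $z,f,g$. It is drawn with probability proportional to its weight in the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
label & weight & $z$ & $f$ & $g$\\\hline
$L$ & $1$ & $0$ & $1$ & $1$\\
$H$ & $\eta$ & $0$ & $1/2$ & $-2/\eta$\\
$H'$ & $\eta$ & $0$ & $0$ & $1/\eta$\\
$D_i$, $1\le i\le k$ & $(1+\eta/2)|\ell_i|$ & $1/i$ & $-\operatorname{sign}\ell_i$ & $0$\\\hline
\end{tabular}
\end{center}
Direct substitution shows that
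\begin{align}
\E[f\,q(z)]&=0&&\text{for every polynomial $q$ of degree less than $k$,}\label{eq:m1}\\
\E[g\,q(z)]=\E[gf\,q(z)]&=0&&\text{for every function $q$.}\label{eq:m2}
\end{align}

\paragraph{Metrics.} Let $\pi=\Pr[L]$, and let $S$ be a constant that is large in terms of $k$, $\eta$ and $\pi$. Put $N=\lfloor n/S\rfloor$, $p=N^{-3/4}$ and $\mu=N^{-1/4}\log n$. The distributions $\mathsf{Yes}$ and $\mathsf{No}$ are generated as follows, with all choices independent.
\begin{enumerate}
\item Each point chooses one of $N$ \emph{cells} uniformly. Each pair of cells is a \emph{ground edge} with probability $p$.
\item Each cell draws a label. In a cell labeled $D_i$, each point takes one of $i$ colors uniformly, and points of the same color are \emph{twins}. Other cells have no twins.
\item Each ground edge is \emph{marked} with probability $\mu$.
\item A ground edge between labels $(z,f,g)$ and $(z',f',g')$ is \emph{real} with probability $(1-ff')/2$. In $\mathsf{Yes}$ only, if the edge is marked, we add $\eta^2gg'/16$ to this probability.
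\item Twins are at distance $n^{-2}$. Points whose cells are joined by a real edge are at distance $1$. All other distances are $2$.
\end{enumerate}
The probabilities in Step 4 lie in $[0,1]$. Indeed, the added term has absolute value at most $1/4$, it is nonzero only if $ff'\ge0$, and it is negative only if $ff'\le1/2$. Twins have equal distances to every other point, so the result is a metric.

\begin{lemma}\label{lem:gap}
With probability $1-o(1)$, $\TSP\ge(2-o(1))\pi n$ under $\mathsf{No}$. With probability at least $0.99-o(1)$, $\TSP\le(1+O(\eta))\pi n$ under $\mathsf{Yes}$.
\end{lemma}
\begin{proof}
With probability $1-o(1)$, the $L$-cells contain $(1\pm o(1))\pi n$ points. Under $\mathsf{No}$ these points are pairwise at distance $2$.

Under $\mathsf{Yes}$, pairs of $L$-cells are real edges independently with probability $\Theta(\log n/N)$. By a union bound, with probability $1-o(1)$ every set of $\lceil\eta\pi N\rceil$ of them spans a real edge. Fix a maximal matching among them, chosen independently of the points. It misses at most $\eta\pi N$ of the $L$-cells.

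Two matched cells with $s$ and $s'$ points contain a path of unit edges on $2\min(s,s')$ points, and $\E|s-s'|=O(\sqrt S)$. So the expected number of points of $L$-cells outside these paths is $O(\eta\pi n+\sqrt S\,N)$. The other cells contain $O(\eta\pi n)$ points labeled $H$ or $H'$ in expectation, and at most $kN$ classes of twins. Join the paths, the classes and the remaining points by edges of length at most $2$, and apply Markov's inequality. Since $S$ is large, $(\sqrt S+k)N\le\eta\pi n$.
\end{proof}

A $(2-\eps)$-approximation therefore distinguishes the two distributions with constant advantage. Fix a deterministic algorithm that makes $Q=\lfloor n^{5/4-\gamma}\rfloor$ queries. It remains to show that its transcripts under $\mathsf{Yes}$ and $\mathsf{No}$ have total variation distance $o(1)$.

\section{Indistinguishability}

We give the algorithm more information. A query is a \emph{hit} if the cells of its two points are equal or form a ground edge. After a hit, both points become \emph{active}. If their cells differ, the ground edge is \emph{discovered}, and the algorithm is told whether it is real. A point also becomes active \emph{automatically} once it has taken part in $1/(10p)$ queries.

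When a point becomes active, the algorithm learns its cell and its twins among the active points. This information determines the answer to every query. Marks are never revealed.

A cell is \emph{active} if it contains an active point, and \emph{heavy} if it contains more than $k$. Let $G$ be the graph of active cells and discovered edges at the end. Its \emph{core} is obtained by repeatedly deleting a cell that is not heavy and has degree at most $1$. A core edge is \emph{exposed} if both of its ends have core degree at least $3$.

\subsection{Comparing the Likelihoods}

\begin{lemma}\label{lem:TV}
The total variation distance between the transcripts is at most
\[
\E_{\mathsf{No}}\Big[\min\big(1,\ \mu\cdot|\{\text{exposed edges}\}|+\mu^2|V(G)|\big)\Big].
\]
\end{lemma}
\begin{proof}
Fix a transcript together with the marks of its discovered edges. Call this outcome \emph{safe} if no exposed edge is marked, and no cell of core degree $2$ lies on two marked core edges. Under $\mathsf{No}$, the marks are independent of the transcript. So the displayed quantity bounds the probability under $\mathsf{No}$ of an unsafe outcome. It suffices to show that each safe outcome has the same probability under both distributions.

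This probability is a product of three terms. The first is the probability that Step 1 agrees with the transcript, and the second is the probability of the marks. Both are the same under $\mathsf{Yes}$ and $\mathsf{No}$. The third is the expectation, over the labels, of a product with one factor for each cell and each edge of $G$.

The factor of a cell whose $j$ active points form $b$ twin classes is
\[
q(z)=z^{j-b}\prod_{i=1}^{b-1}(1-iz),
\]
a polynomial of degree $j-1$. The factor of an edge is $\frac12\mp\frac12ff'$. For a marked edge under $\mathsf{Yes}$, it has the further term $\pm\eta^2gg'/16$.

Consider a cell that is not heavy and has degree at most $1$. By \eqref{eq:m1} and \eqref{eq:m2}, averaging over its label gives $\E[q(z)]$, times $1/2$ if it has an edge. This does not depend on the label of its neighbor or on the distribution. Repeating this step reduces the product to the core.

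Expand the product over the core under $\mathsf{Yes}$. The terms with no factor $gg'$ make up the product under $\mathsf{No}$. Any other term uses $gg'$ on some marked edge. By safety, that edge has an end of core degree at most $2$ whose other edge, if there is one, is unmarked. As a function of the label of that end, the term has the form $g\,q(z)(\alpha+\alpha'f)$. By \eqref{eq:m2} its expectation is zero.
\end{proof}

\subsection{Bounding the Core}

\begin{lemma}\label{lem:core}
Under $\mathsf{No}$, with probability $1-o(1)$, $G$ has $O(n^{1/2-\gamma})$ cells and $O(n^{1/4-\gamma/2})$ exposed edges.
\end{lemma}
\begin{proof}
Say that a query \emph{probes} the pair of cells of its points. Condition on the random choices of Steps 2--4, which can be drawn for all cells, points and pairs of cells independently of Step 1. We use two properties.
\begin{itemize}
\item[(G1)] Given the history and the cells of all points, a pair that has not been probed is a ground edge with probability $p$.
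\item[(G2)] Given the history, the ground graph, and the cells of all other points, an inactive point is uniform over at least $N/2$ cells.
\end{itemize}
For (G2), we discard the exponentially unlikely event that some ground degree exceeds $2Np$. The history then says only that the queries of the point were not hits. This excludes at most $(2Np+1)\lceil1/(10p)\rceil\le N/2$ cells.

\paragraph{Active cells.} By (G1), at most $2Qp$ edges are discovered with probability $1-o(1)$. There are at most $20Qp$ automatic activations. By (G2), the expected number of hits inside one cell that involve an inactive point is $O(Q/N)$. So with probability $1-o(1)$ there are at most $m=O(Qp)=O(n^{1/2-\gamma})$ active cells. We stop the process if this bound is exceeded.

A discovered edge is \emph{extra} if both its cells were already active. There are at most $m^2$ pairs of active cells. So by (G1) the expected number of extra edges is at most $m^2p=O(n^{1/4-2\gamma})$. Every other discovered edge activates a new cell, which we make a child of the other end. These edges form a rooted forest $F$.

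\paragraph{Revisits.} A \emph{revisit} is the activation of a point in a cell that already has an active point. Simultaneous activations are taken one at a time. A heavy cell has at least $k$ revisits.

By (G2), the expected number of automatic revisits is $O(m\cdot m/N)=o(1)$. Also by (G2), an expected $O(Qm/N)$ queries involve an inactive point of an active cell. By (G1), the expected number of these that discover a new edge is $O(Qmp/N)=o(1)$. So with probability $1-o(1)$, each revisit of a cell $c$ by a point $u$ comes from a query $(u,v)$ in which the cell of $v$ is $c$, or is joined to $c$ by an edge discovered earlier.

Put $\theta=Nn^{-\gamma/2}$. Call a cell $c$ \emph{special} if one of the following holds:
\begin{enumerate}
\item[(a)] it is an end of an extra edge;
\item[(b)] it has a revisit in which $v$ lies in $c$ or in a child of $c$;
\item[(c)] its points take part in more than $\theta$ queries while they are active.
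\end{enumerate}
Given the cell of $v$, by (G2) the point $u$ lies in that cell or its parent with probability at most $4/N$. So the expected number of cells of type (b) is $O(Q/N)$. There are at most $2Q/\theta$ cells of type (c). By Markov's inequality, with probability $1-o(1)$, the numbers of special cells and of extra edges are both $O(n^{1/4-\gamma/2})$.

\paragraph{Heavy cells.} We claim that with probability $1-o(1)$, every heavy cell is special or is a child of a special cell. Let $c$ be heavy and not special. All its revisits come from queries $(u,v)$ with $v$ in its parent $c'$. Suppose that $c'$ is not special either. Then $v$ was already active in each of these queries, since otherwise $c'$ would satisfy (b).

So $c$ receives $k$ revisits during the first $\theta$ queries, after its activation, that involve an active point of $c'$. By (G2), each such query causes a revisit of $c$ with conditional probability at most $2/N$. The probability that this happens to any of the at most $m$ cells is at most $m(2\theta/N)^k=o(1)$, because $k\gamma/2\ge1$.

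\paragraph{Exposed edges.} Let $B$ be the set of special cells, and let $F_B$ be the union of $B$ and the paths of $F$ between special cells. Add to $F_B$ the extra edges and the edges from special cells to their heavy children. The rest of $G$ consists of trees, pendant or separate, with no heavy cell of their own. So it is deleted when the core is formed.

A cell of core degree at least $3$ is therefore special, or has degree at least $3$ in $F_B$. All leaves of $F_B$ are special, so there are at most $2|B|$ such cells. They span at most $2|B|$ edges of $F$. Every other exposed edge is extra.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:lower}.} By Lemmas~\ref{lem:TV} and~\ref{lem:core}, the total variation distance is at most
\[
o(1)+O(\mu n^{1/4-\gamma/2})+O(\mu^2n^{1/2-\gamma})=o(1).
\]
This holds for every deterministic algorithm with $Q$ queries, and hence for every randomized one. By Lemma~\ref{lem:gap}, no such algorithm is a $(2-\eps)$-approximation. \qed

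\section{Future Directions}

The exponent for general metrics lies between $1.25$ and $1.5$, and we were not able to determine it. For Steiner trees the corresponding exponent is exactly $1.5$ \cite{MRTV26}. Any polynomial improvement to Lemma~\ref{lem:one} would improve Theorem~\ref{thm:general}, since the rest of the algorithm uses $n^{1+O(\gamma)}$ queries. It is also open whether the settings of Theorem~\ref{thm:special} allow $\tO(n)$ queries with one fixed $\delta>0$.

\end{document}
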